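# Asymptotic cohomology of transcendental classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct asymptotic cohomology functions in all degrees for arbitrary real $(1,1)$-classes on a compact Kähler manifold. They are locally Lipschitz, bimeromorphically invariant and semicontinuous in families. They satisfy Serre duality, and the construction yields a Riemann–Roch formula and the strong Morse inequalities. In degree zero we recover the volume, and on projective manifolds we recover Küronya's functions.

## 1. Introduction

### 1.1. Motivation

Let $X$ be a connected compact Kähler manifold of dimension $n$. For a holomorphic line bundle $L$, put
$$\hat h^q(L)=\limsup_{k\to\infty}\frac{n!}{k^n}\dim H^q(X,L^k).$$
When $X$ is projective, Küronya [Kür06] extended these numbers to continuous functions on the real Néron–Severi space.

For $q=0$ there is an extension to all of $H^{1,1}(X,\mathbb R)$, namely Boucksom's volume [Bou02]. It underlies the theory of transcendental b-divisors. The finer results of that theory, such as the exact formula for the loss of mass in [Xia26], depend on the transcendental Morse inequality of [BDPP13]. For line bundles, this inequality comes from comparing $H^0$ with $H^1$. A transcendental class has no obvious substitute for $H^1$.

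Demailly [Dem10, §1] proposed to extend every $\hat h^q$ naturally to $H^{1,1}(X,\mathbb R)$. For a smooth closed real $(1,1)$-form $\beta$, let $X(\beta,q)$ be the set where $\beta$ has signature $(n-q,q)$, and put
$$M_q(\beta)=\int_{X(\beta,q)}|\beta^n|.$$
His candidate was $\inf_{\beta\in\alpha}M_q(\beta)$. It bounds $\hat h^q(L)$ from above, and he left open whether it is an extension.

Several inequalities predicted by such a theory have since been proved directly. The Morse inequality for differences of nef classes is due to Witt Nyström [WN19] on projective manifolds and to Tosatti [Tos26] in general. Liu–Ma–Marinescu–Qin [LMMQ26] proved $\operatorname{vol}\{\beta\}\ge M_0(\beta)-M_1(\beta)$ in many cases, and on all compact Kähler manifolds under a canonical nonvanishing hypothesis. In this paper we construct the functions themselves.

### 1.2. Main results

**Theorem A.** *There are canonical functions $\hat h^q\colon H^{1,1}(X,\mathbb R)\to\mathbb R_{\ge0}$, for $0\le q\le n$, with the following properties.*

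1. *They are homogeneous of degree $n$, and*
$$|\hat h^q(\alpha)-\hat h^q(\alpha')|\le C(\|\alpha\|+\|\alpha'\|)^{n-1}\|\alpha-\alpha'\|.$$
2. *We have $\hat h^0(\alpha)=\operatorname{vol}\alpha$ and $\hat h^q(\alpha)=\hat h^{n-q}(-\alpha)$.*
3. *We have $\hat h^q(\pi^*\alpha)=\hat h^q(\alpha)$ for every bimeromorphic morphism $\pi\colon X'\to X$ of compact Kähler manifolds.*
4. *Let $(X_t)$ be a smooth proper family over a disc with $X_0=X$, and let $\alpha_t$ be a flat family of real $(1,1)$-classes. Then $\limsup_{t\to0}\hat h^q(\alpha_t)\le\hat h^q(\alpha_0)$.*
5. *We have $\hat h^q(c_1(L))\ge\hat h^q(L)$, with equality when $X$ is projective.*

By (3), these are functions of transcendental Cartier b-divisors.

As for line bundles, the construction involves a limit in a parameter $k\to\infty$. Fix an ultrafilter $\mathcal U$ on $(0,\infty)$ converging to $\infty$. We define numbers $h^q_{\mathcal U}(\alpha)$ by taking the limit along $\mathcal U$, and set $\hat h^q=\sup_{\mathcal U}h^q_{\mathcal U}$. Identities involving several degrees hold before taking this supremum.

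**Theorem B.** *For every $\mathcal U$ and every smooth $\beta\in\alpha$, there are numbers $\rho_q\ge0$, with $\rho_{-1}=\rho_n=0$, such that*
$$M_q(\beta)=h^q_{\mathcal U}(\alpha)+\rho_q+\rho_{q-1}.$$
*In particular,*
$$\sum_{q=0}^n(-1)^qh^q_{\mathcal U}(\alpha)=\alpha^n,\qquad \sum_{j\le q}(-1)^{q-j}h^j_{\mathcal U}(\alpha)\le\sum_{j\le q}(-1)^{q-j}M_j(\beta).$$

The case $q=1$ gives the inequality of [LMMQ26] without the nonvanishing hypothesis.

We first find Stein open sets whose complements have arbitrarily small capacity, and on which $\beta$ has a global potential. On such a set we count compactly supported forms which are $\bar\partial$-closed up to an error $e^{-k\ell}$, and which pair nontrivially with similar forms of complementary degree. The main point is that, as $\ell\to\infty$, this count becomes independent of the open set and of $\beta$. We prove this by differentiating Gram determinants with respect to the weight.

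The Stein sets replace the plurisupported currents considered in [WN19, McC21]. The idea of confining the failure of integrability to a small set appears in [LMMQ26], where that set is a neighbourhood of a divisor. Exponentially small eigenvalues in this context were studied by Berman [Ber11].

Two questions are not settled here. We do not prove that $h^q_{\mathcal U}$ is independent of $\mathcal U$ for $0<q<n$. We also do not prove equality in Theorem A(5) in these degrees when $X$ is not projective.

## 2. Preliminaries

We fix a Kähler form $\omega$ and write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. We also fix Kähler forms $\gamma_1,\dots,\gamma_m\le\omega$ whose classes form a basis of $H^{1,1}(X,\mathbb R)$, and use the associated $\ell^1$-norm.

For a quantity $r$ depending on $k$, put $[r]=n!\,r/k^n$. The symbol $o(1)$ refers to $k\to\infty$ with all other data fixed. Fatou's lemma is always applied along sequences of values of $k$.

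### 2.1. Quasi-plurisubharmonic functions

Let $\mathcal P$ be the set of continuous $\omega$-psh functions with maximum $0$, and $\mathcal P^\infty$ the subset of smooth ones. Recall that
$$\int_X|\psi|\,\omega^n\le C\qquad(\psi\in\mathcal P).\tag{2.1}$$

**Lemma 2.1.** *Given $\psi_1,\dots,\psi_N\in\mathcal P$, there is $\psi\in\mathcal P^\infty$ with $|\psi_j|\le N(|\psi|+C)$ for all $j$.*

*Proof.* The average of the $\psi_j$ has maximum at least $-C$, by (2.1). Approximate it uniformly by a smooth $\omega$-psh function [BK07] and normalize. ∎

Fix smooth nonincreasing functions $\eta_0,\eta_1\colon(-\infty,0]\to[0,1]$, equal to $1$ on $(-\infty,-2]$. We require $\eta_0=0$ on $[-1,0]$, and $|t|/3\le\eta_1(t)\le|t|$ on $[-3,0]$.

**Lemma 2.2.** *Suppose $\pm\beta\le A\omega$. For $i=0,1$, let $\psi_i\in\mathcal P^\infty$, $w_i=\eta_i(\psi_i/D_i)$ and $|\lambda_i|\le\delta D_i$, where $\delta\le1$. Then for $0\le f\le1$,*
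$$\int_Xf\,|(\beta+\lambda_0dd^cw_0+\lambda_1dd^cw_1)^n|\le C_A\Big(\int_Xf\omega^n+\delta\Big).$$

*Proof.* The form $\Theta_i=\omega+dd^c(D_ie^{\psi_i/D_i})$ dominates
$$e^{\psi_i/D_i}\big(\omega+dd^c\psi_i+D_i^{-1}d\psi_i\wedge d^c\psi_i\big).$$
Hence $\pm dd^cw_i\le CD_i^{-1}(\omega+\Theta_i)$. The integrand is therefore at most $f\,(A\omega+C\delta(\omega+\Theta_0+\Theta_1))^n$. Expand, and use $\{\Theta_i\}=\{\omega\}$. ∎

**Lemma 2.3.** *Let $p$ be pluriharmonic on a Stein manifold $Y$, and let $K\subset Y$ be compact. For every $k>0$ there is a nowhere vanishing holomorphic function $g_k$ near $K$ such that $\log|g_k|^2-kp$ is bounded on $K$, uniformly in $k$.*

*Proof.* Shrink $Y$ so that it has finite topology. Since $Y$ is Stein, each class in $H^1(Y,\mathbb R)$ is represented by $d^c$ of a pluriharmonic function, which we may choose linearly in the class. The class of $k\,d^cp$ is at bounded distance from the integral lattice. So there are pluriharmonic functions $p_k$, uniformly bounded on $K$, such that $d^c(kp-p_k)$ has integral periods. Then $kp-p_k=\log|g_k|^2$. ∎

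### 2.2. Quasi-harmonic forms

Let $\varphi$ be smooth near the closure of an open set $\Omega\subset X$, and put $\beta=dd^c\varphi$. On $(0,q)$-forms we use the norm $\|s\|^2=\int_\Omega|s|^2e^{-k\varphi}\,dV_\omega$. A set used as a subscript indicates integration over that set. Let $\vartheta$ be the formal adjoint of $\bar\partial$, and put
$$Q(s)=\|\bar\partial s\|^2+\|\vartheta s\|^2.$$
For forms of mixed degree, $Q$ is summed over the components. Everything below also applies to forms with values in a fixed Hermitian line bundle, such as $K_X$.

**Theorem 2.4** ([Dem85, Théorèmes 2.16 and 3.14]; see also [MM07, §3.2]). *Suppose $\Omega$ has smooth boundary. Let $N_k(\lambda)$ be the largest dimension of a space of compactly supported $(0,q)$-forms on which $Q\le\lambda k\|\cdot\|^2$. As $\lambda\to0^+$, both the upper and the lower limit of $[N_k(\lambda)]$ tend to $\int_{\Omega(\beta,q)}|\beta^n|$.*

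A family $W_k$ of finite-dimensional spaces of $L^2$ forms on $\Omega$ is *quasi-harmonic* if $Q\le o(k)\|\cdot\|^2$ on $W_k$. Derivatives are taken in the sense of distributions, with no boundary condition.

**Lemma 2.5.** *Let $W_k$ be quasi-harmonic.*

1. *Suppose $W_k$ has pure degree $q$, and $\|u\|_K\ge c\|u\|$ on $W_k$ for a compact set $K\subset\Omega$ and some $c>0$. Then $[\dim W_k]\le\int_{K(\beta,q)}|\beta^n|+o(1)$. In mixed degree the same holds with $\int_K|\beta^n|$.*
2. *Suppose $\dim W_k=O(k^n)$, and let $f\ge0$ be continuous with compact support in $\Omega$. The trace of the Hermitian form $\langle fu,u\rangle$ on $W_k$ satisfies*
$$[\operatorname{tr}_{W_k}f]\le\int f\,|\beta^n|+o(1).$$

*Proof.* (1) Take a cutoff $\zeta$ equal to $1$ on $K$. The map $u\mapsto\zeta u$ is injective on $W_k$, and $Q(\zeta u)\le o(k)\|\zeta u\|^2$. Apply Theorem 2.4 on shrinking neighbourhoods of $K$.

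(2) For each $c>0$, part (1) bounds the number of eigenvalues of $\|\cdot\|_K^2$ above $c^2$. Letting $c\to0$ gives the assertion for the indicator function of $K$. Now integrate over the sets $K=\{f\ge t\}$ and use Fatou's lemma. ∎

## 3. Large Stein open sets

**Theorem 3.1.** *Let $\gamma$ be a Kähler form and $D>0$. There is a continuous $\gamma$-psh function $\psi$ with maximum $0$ such that $\{\psi>-D\}$ is Stein and $\gamma+dd^c\psi=0$ on this set.*

The first step of the proof uses the approximation technique of Duval–Sibony [DS95].

*Proof.* Call a pair $(b,u)$ *admissible* if $b$ is smooth with $\gamma+dd^cb>0$, the function $u\ge b$ is continuous, and $\gamma+dd^cu=0$ on $\{u>b\}$. Then $u$ is $\gamma$-psh. The set $\{u>b\}$ is Stein, because $-\log(u-b)$ is a strictly psh exhaustion.

Fix a point $x_0$, and a local potential $\rho_0$ of $\gamma$ with a strict minimum $0$ at $x_0$. For small $c>0$, the pair $(0,\max(c-\rho_0,0))$ is admissible, as in [Tos26, §2.1].

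Choose a finite partition of unity $(\chi_j)$ subordinate to coordinate balls. Choose $\varepsilon>0$ such that $\gamma-\varepsilon dd^c(\chi_1+\dots+\chi_j)>0$ for all $j$. We prove the following.

*Claim.* Let $(b,u)$ be admissible with $u(x_0)>b(x_0)$, and let $\chi=\chi_j$ satisfy $\gamma+dd^c(b-\varepsilon\chi)>0$. For every small $\eta>0$ there is an admissible pair $(b',u')$ with
$$b'=b-\varepsilon\chi+7\eta,\qquad u'(x_0)\ge u(x_0)-\eta.$$

The claim implies the theorem. Apply it cyclically to the $\chi_j$, choosing the successive values of $\eta$ with small sum. After each full cycle $b$ is constant, and $u(x_0)-b$ tends to infinity. Eventually $\psi=\max(u-\max u,-D)$ works.

**Step 1.** We construct an approximate solution. Let $B$ be a coordinate ball containing $\operatorname{supp}\chi$, with $\gamma=dd^c\rho$ near $\overline B$. Lemma 2.3 gives holomorphic functions $g_k$ near $\overline B\cap\{u\ge b+\eta\}$ with
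$$\log|g_k|^2=k(\rho+u)+O(1).$$
Let $\kappa$ be a smooth cutoff equal to $0$ on $\{u\le b+\eta\}$ and to $1$ on $\{u\ge b+2\eta\}$. Hörmander's estimate gives a holomorphic function $f_k=\kappa g_k-t_k$ on $B$ with
$$\int_B|t_k|^2e^{-k(\rho+b+2\eta)}\le C.$$

Put $u_k=k^{-1}\log|f_k|^2-\rho$. By the mean value inequality, $u_k\le\max(u,b+2\eta)+o(1)$ locally uniformly on $B$. Moreover, $t_k/g_k\to0$ locally uniformly on $B\cap\{u>b+2\eta\}$. So $u_k\to u$ smoothly on that set.

Take a cutoff $\zeta\in C_c^\infty(B)$ equal to $1$ near $\operatorname{supp}\chi$, and set
$$\tilde u=(1-\zeta)u+\zeta u_k,\qquad b_1=b-\varepsilon\chi+4\eta.$$
For large $k$, every point of $\{\tilde u\ge b_1\}$ lies in $\operatorname{supp}\chi$ or in $\{u\ge b+3\eta\}$. Hence $\{\tilde u\ge b_1\}$ is compact, $\tilde u$ is smooth near it, and $\gamma+dd^c\tilde u\to0$ uniformly on it.

Put $v=(1-\tau)\tilde u+\tau b_1$, with $\tau>0$ small and then $k$ large. The sets $Y_c=\{v>b_1+c\}$, for $c\ge0$, are Stein. The form $\theta=\gamma+dd^cv$ is Kähler on $Y_0$, and $v(x_0)\ge u(x_0)-\eta$.

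**Step 2.** We make the equation exact. Choose $0<c<c'<\eta$ such that $Y_c$ has finite topology. Every class in $H^2(Y_c,\mathbb R)$ has a closed $(1,1)$-representative, since $Y_c$ is Stein. We can therefore write $\theta=\sum a_i\theta_i$ with $a_i>0$, where the closed forms $\theta_i$ have rational classes and are positive on $\overline{Y_{c'}}$.

For divisible $k$, the form $k\theta_i$ is the curvature of a Hermitian holomorphic line bundle. Hörmander's estimate on $Y_{c'}$ gives sections $s_i$ with $|s_i(x_0)|=1$ and $|s_i|\le e^{o(k)}$ on $K=\{v\ge b_1+\eta\}$. The function
$$u''=v+k^{-1}\sum a_i\log|s_i|^2$$
satisfies $\gamma+dd^cu''=0$ away from its poles. For large $k$ it is less than $b'=b_1+3\eta$ near $\partial K$. Set $u'=\max(u'',b')$ on $K$, and $u'=b'$ elsewhere. ∎

**Definition 3.2.** A *chart* for $\beta$ is a triple $\mathfrak c=(\psi,D,\varphi)$, where $\psi\in\mathcal P^\infty$, $D\ge1$, and $dd^c\varphi=\beta$ on a Stein neighbourhood of $\{\psi\ge-3D\}$. Its *depth* is $D$, and its *core* is $\{\psi>-D\}$.

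**Corollary 3.3.** *Every $\beta$ has arbitrarily deep charts. We may require the Stein neighbourhood to avoid a given proper analytic subset $Z$, and to trivialize a given line bundle $E$.*

*Proof.* Write $\beta=\sum c_i\gamma_i+dd^cg$, and let $\psi_i$ be given by Theorem 3.1 for $\gamma_i$. Then $g-\sum c_i\psi_i$ is a potential on the intersection $Y$ of the corresponding Stein sets. By Lemma 2.1, we can arrange $\{\psi\ge-3D\}\subset Y$ for any given $D$.

Choose $x\notin Z$ with $\psi(x)\ge-1$. Choose a section $\sigma$ of $E|_Y$ which vanishes on $Z$ but not at $x$, with $|\sigma|\le1$ on $\{\psi\ge-3D\}$. For small $\tau>0$, the function
$$\max(\psi/2+\tau\log|\sigma|^2,\,-D)$$
extends by $-D$ to a continuous $\omega$-psh function. It is at least $-1$ at $x$, and equals $-D$ outside the Stein set $Y\setminus\{\sigma=0\}$. Smooth and normalize it. Since $D$ is arbitrary, the assertion follows. ∎

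## 4. Approximate cohomology classes

In this section, constants $C$ depend only on $(X,\omega)$, the $\gamma_i$, and a bound $A$ with $\pm\beta\le A\omega$ for the forms involved.

### 4.1. Systems

On $(n,n-q)$-forms we use the dual weight $e^{k\varphi}$. The Hodge star identifies these forms isometrically with $(0,q)$-forms, and exchanges $\bar\partial$ and $\vartheta$ up to sign.

**Definition 4.1.** An *$(a,\ell)$-system* of degree $q$ and rank $r$ in $(U,\varphi)$ is a pair of linear maps $S,T$ from $\mathbb C^r$ to the compactly supported $L^2$ forms on $U$ of bidegrees $(0,q)$ and $(n,n-q)$, such that
$$\int Sx\wedge Ty=\sum x_iy_i,\qquad \|S\|^2,\|T\|^2\le e^{ka},\qquad\|\bar\partial S\|^2,\|\bar\partial T\|^2\le e^{-k\ell}.$$
Its *defect* is $\Delta=k^{-1}\log(\det S^*S\cdot\det T^*T)$.

For a chart $\mathfrak c$, let $r_k$ be the supremum of the ranks of such systems in its core, and put
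$$r^q(\mathfrak c;a,\ell)=\lim_{\mathcal U}[r_k].$$
This is nonincreasing in $\ell$.

Suppose that two potentials of $\beta$ are defined on a Stein neighbourhood of $\overline U$. By Lemma 2.3, the substitution $(S,T)\mapsto(S/g_k,g_kT)$ passes from one to the other, changing the norms by bounded factors. We call this a *change of gauge*.

### 4.2. Excision

The next result moves a system into a smaller open set, and allows a change of the weight.

**Proposition 4.2.** *Let $(\psi,D,\varphi)$ be a chart, let $\psi'\in\mathcal P^\infty$ and $a\ge1$, and suppose $2000a\le\ell\le D'\le D$. Assume that $U'=\{\psi'>-3D'\}$ is contained in the core. Let $\varphi'$ be smooth on $U'$, with*
$$|\varphi'-\varphi|\le a+\frac{\ell\,|\psi'|}{200D'}.\tag{4.1}$$
*Given $(a,\ell)$-systems of rank $r=O(k^n)$ in the core, there are $(\ell/250,\,0.22\,\ell)$-systems in $(U',\varphi')$ whose rank $r'$ and defect $\Delta'$ satisfy*
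$$[r']\ge[r]-\frac{C\ell}{D'}-o(1),\qquad[\Delta']\le6a[r]+\frac{C\ell^2}{D'}+o(1).$$

*Proof.* Put $\Omega=\{\psi>-3D\}$, $w_0=\eta_0(\psi/D)$ and $w_1=\eta_1(\psi'/D')$. The function $w_1-w_0$ has compact support in $\Omega$, and
$$0\le w_1-w_0\le\min(1,|\psi'|/D').$$
Let $\Lambda=\ell/4$ and $\epsilon=e^{-k\ell/2}$. For $\tau\in[0,1]$, let $\|\cdot\|_\tau$ be the norm on $\Omega$ obtained by replacing $\varphi$ with $\varphi-\Lambda((1-\tau)w_0+\tau w_1)$. Define a Hermitian form on $\mathbb C^r$ by
$$G_\tau(x)=\min_v\big(\|Sx-\bar\partial v\|_\tau^2+\epsilon\|v\|_\tau^2\big).$$
Here $v$ runs over the closure of the compactly supported smooth $(0,q-1)$-forms in the graph norm of $\bar\partial$. For the minimizer, write $s=Sx-\bar\partial v$ and $u=(s,\sqrt\epsilon\,v)$. These depend linearly on $x$, and $\|u\|_\tau^2=G_\tau(x)$.

**Step 1.** The space $W_\tau$ of the forms $u$ is quasi-harmonic for the weight at time $\tau$.

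Pairing $Sx=s+\bar\partial v$ with $T\bar x$ gives $|x|\le2e^{ka/2}G_\tau(x)^{1/2}$. Thus
$$\tfrac14e^{-ka}\le G_\tau\le e^{k(a+\Lambda)},\qquad G_0\le e^{ka}.\tag{4.2}$$
The Euler–Lagrange equation is $\vartheta_\tau s=\epsilon v$, so $\vartheta_\tau v=0$. The other terms of $Q(u)$ satisfy
$$\|\vartheta_\tau s\|_\tau^2\le\epsilon G_\tau(x),\qquad\|\bar\partial s\|_\tau^2\le e^{k(\Lambda-\ell)}|x|^2,\qquad\epsilon\|\bar\partial v\|_\tau^2\le4\epsilon e^{k(a+\Lambda)}|x|^2.$$
By (4.2), all three are $o(1)G_\tau(x)$.

**Step 2.** We compare $G_1$ with $G_0$. By minimality, only the variation of the weight contributes to the derivative of $G_\tau$. Hence
$$\frac{d}{d\tau}\log\det G_\tau=k\Lambda\operatorname{tr}_{W_\tau}(w_1-w_0).$$
Lemmas 2.5 and 2.2, together with (2.1) and Fatou's lemma, give
$$\big[k^{-1}\log(\det G_1/\det G_0)\big]\le C\ell^2/D'+o(1).\tag{4.3}$$
Since $G_1\ge G_0$, we have $G_1\le e^{k(a+\ell/400)}$ on a subspace $E$ with $[\operatorname{codim}E]\le C\ell/D'+o(1)$.

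Apply the same construction to $T$, with $-\varphi$ in place of $\varphi$. It gives forms $t=Ty-\bar\partial v'$ and a subspace $E'$. From now on $\tau=1$, and $x,\bar y\in E\cap\overline{E'}$.

**Step 3.** We cut off. Take a cutoff $\zeta\in C_c^\infty(U')$ equal to $1$ on $\{\psi'\ge-2D'\}$. By Stokes' formula,
$$\int s\wedge t=\sum x_iy_i\pm\int v\wedge\bar\partial Ty\pm\int\bar\partial Sx\wedge v'.$$
The last two terms are $o(1)|x||y|$ by (4.2). So is $\int(1-\zeta^2)s\wedge t$, because $w_1=1$ wherever $\zeta\ne1$. The pairing of $\zeta s$ with $\zeta t$ is therefore the identity up to $o(1)$. We normalize it by composing with its inverse.

By (4.1), we have $|\varphi'-\varphi|\le a+\Lambda w_1/10$ on $U'$. For the weight $\varphi'$, the squared norm of $\zeta s$ is thus at most $e^{ka}G_1(x)$. That of $\bar\partial\zeta\wedge s$ is $O(e^{k(a-0.9\Lambda)})G_1(x)$, and $\zeta\bar\partial Sx$ is exponentially smaller than required. The same holds for $t$. This proves the stated bounds on the norms.

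Finally, (4.2) and (4.3) bound the sum of the positive logarithms of the eigenvalues of $G_1$. They therefore bound the determinant of its restriction to any subspace, which gives the estimate for $\Delta'$. ∎

### 4.3. Comparison with Morse integrals

Fix a chart $(\psi,D,\varphi)$ for $\beta$ and a number $\ell_0\ge1$. Put
$$K=\{\psi\ge-D/2\},\qquad U=\{\psi>-D\},\qquad U^+=\{\psi>-3D\}.$$
By Theorem 2.4 and (2.1), there are numbers $1\le\mu=o(k)$ and spaces $V^q$ of smooth $(0,q)$-forms supported in $K$ such that $Q\le\mu\|\cdot\|^2$ on $V^q$, and
$$[\dim V^q]\ge M_q(\beta)-C/D-o(1).$$
Consider the following Hermitian forms on $V^q$, where $s,t$ run over the compactly supported smooth $(0,q)$-forms on $U^+$:
$$\mathcal A(e)=\inf_s\big(\|e-s\|^2+e^{k\ell_0}\|\bar\partial s\|^2\big),\qquad\mathcal B(e)=\inf_t\big(\|e-t\|^2+e^{k\ell_0}\|\vartheta t\|^2\big).$$
Let $y_q$ and $x_{q-1}$ be the numbers of eigenvalues of $\mathcal A$ and $\mathcal B$, respectively, which are at least $1/100$. Note that $y_n=x_{-1}=0$. We also put $y_{-1}=x_n=0$.

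**Proposition 4.3.**

1. *For every $a>0$ and large $k$, there is an $(a,\ell_0)$-system in $(U^+,\varphi)$ of rank at least $\dim V^q-y_q-x_{q-1}$.*
2. *Suppose $40\ell_0\le\ell\le D$. Consider $(\ell/40,\ell)$-systems in $(U,\varphi)$ of rank $r=O(k^n)$ and defect $\Delta$. Then*
$$[r+x_q+x_{q-1}]\le M_q(\beta)+C\,\frac{[\Delta]+\ell_0}{\ell}+\frac{C\ell}{D}+o(1).$$
*The same inequality holds with $y$ in place of $x$.*

*Proof.* (1) On a subspace of codimension at most $y_q+x_{q-1}$, both $\mathcal A$ and $\mathcal B$ are less than $\|e\|^2/100$. Approximate the minimizers, linearly in $e$, by compactly supported forms $s,t$. Both lie within $\|e\|/10$ of $e$, so their pairing differs from the identity by at most $0.21$. Apply the Hodge star to $t$ and normalize the pairing.

(2) By duality it suffices to treat $x$.

**Step 1.** We describe the forms counted by $x$. Let $F^q\subset V^q$ be the span of the $x_{q-1}$ eigenvectors in question. For $e\in F^q$, let $t$ be the minimizer for $\mathcal B(e)$ in the closure of the compactly supported forms. Put $b(e)=e-t$ and $\sigma(e)=e^{k\ell_0}\vartheta t$. The Euler–Lagrange equation gives
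$$b(e)=\bar\partial\sigma(e),\qquad\langle b(e),e\rangle=\mathcal B(e)\ge\frac{\|e\|^2}{100},\qquad\|b(e)\|^2+e^{-k\ell_0}\|\sigma(e)\|^2\le\|e\|^2.\tag{4.4}$$
In particular $\|b(e)\|_K\ge\|e\|/100$. We also have $\bar\partial b(e)=0$ and $\|\vartheta b(e)\|\le2\sqrt\mu\|e\|$.

**Step 2.** We construct quasi-harmonic representatives. Let $w=\eta_0(\psi/D)$. For $0\le\tau\le\ell/4$, let $\|\cdot\|_\tau$ be the norm on $U^+$ for the weight $\varphi+\tau w$, and put $\epsilon=e^{-k(\ell/4+\tau)}$. For $z=(\xi,e)\in Z=\mathbb C^r\oplus F^{q+1}$, set
$$G_\tau(z)=\min_v\big(\|S\xi+\sigma(e)-\bar\partial v\|_\tau^2+\epsilon\|v\|_\tau^2\big).$$
This time $v$ runs over all $L^2$ forms with $\bar\partial v\in L^2$. For the minimizer, write $s=S\xi+\sigma(e)-\bar\partial v$ and $u=(s,\sqrt\epsilon\,v)$. Taking $v=0$, and using Fischer's determinant inequality, we get
$$G_\tau\le2e^{k\ell/40},\qquad\det G_\tau\le\det(S^*S)\,e^{k\ell_0x_q}.\tag{4.5}$$

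Test $s$ against the components of $T$, and against the forms $\vartheta f$, where $f$ runs over an orthonormal basis of $F^{q+1}$. These test forms are supported in $U$, where the weight is unchanged. The resulting endomorphism of $Z$ is
$$\begin{pmatrix}1&N\\0&\mathcal B\end{pmatrix}+O(e^{-k\ell/5}),\qquad\|N\|\le e^{k\ell/40}.$$
The error comes from $\int v\wedge\bar\partial T$ and from $\bar\partial S$. The inverse of this matrix has norm $O(e^{k\ell/40})$, and its determinant has modulus at least $200^{-\dim Z}$. By the Cauchy–Schwarz inequality for Gram determinants,
$$G_\tau\ge e^{-k\ell/10},\qquad\det G_\tau\cdot\det(T^*T)\,\mu^{x_q}\ge200^{-2\dim Z}.\tag{4.6}$$

The second row of the matrix also gives $\|e\|\le200\sqrt\mu\,\|u\|_\tau$. Since $\bar\partial s=\bar\partial S\xi+b(e)$, we obtain $\|\bar\partial s\|_\tau^2\le C\mu\|u\|_\tau^2$. The remaining terms of $Q(u)$ are handled as in Proposition 4.2, using (4.5) and (4.6). Thus the space $W_\tau$ of the forms $u$ is quasi-harmonic, of dimension $r+x_q$.

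**Step 3.** On average over $\tau$, these forms are concentrated on $K$ and in degree $q$.

Let $p(\tau)$ be the trace on $W_\tau$ of $\langle wu,u\rangle_\tau+\epsilon\|v\|_\tau^2$. Then $\frac d{d\tau}\log\det G_\tau=-kp(\tau)$. By (4.5) and (4.6),
$$\int_0^{\ell/4}[p(\tau)]\,d\tau\le[\Delta]+C\ell_0+o(1).\tag{4.7}$$

Take a cutoff $f$ equal to $1$ on $\{-2D\le\psi\le-D/2\}$ and supported in $\{-3D<\psi<-D/4\}$. Lemmas 2.5 and 2.2 give $[\operatorname{tr}_{W_\tau}f]\le C\ell/D+o(1)$. Note that $w+f\ge1$ outside $K$. Hence, with $\theta=10^{-3}$, there is a subspace $W'_\tau$ with
$$[\operatorname{codim}W'_\tau]\le C[p(\tau)]+C\ell/D+o(1)$$
on which $\|s\|^2_{\tau,U^+\setminus K}+\epsilon\|v\|_\tau^2\le\theta^2\|u\|_\tau^2$.

**Step 4.** We count. Let $u\in W'_\tau$ and $e'\in F^q$. The Euler–Lagrange equation gives
$$\langle s,b(e')\rangle_\tau=\epsilon\langle v,\sigma(e')\rangle_\tau=o(1)\|u\|_\tau\|e'\|.$$
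Therefore $|\langle s,b(e')\rangle_K|\le2\theta\|u\|_\tau\|e'\|$. On the other hand, $\|s\|_K\ge\|u\|_\tau/2$ and $\|b(e')\|_K\ge\|e'\|/100$. It follows that
$$\|s+b(e')\|_K\ge c\,(\|u\|_\tau+\|e'\|)$$
for an absolute constant $c>0$.

The forms $s+b(e')$, restricted to $U$, thus satisfy the hypotheses of Lemma 2.5(1). We conclude that $[\dim W'_\tau+x_{q-1}]\le M_q(\beta)+o(1)$. Average over $\tau$, using (4.7) and Fatou's lemma. ∎

### 4.4. The limit

**Theorem 4.4.** *Let $\mathfrak c$ run over the charts for $\beta$, with depth $D$ tending to infinity. Then*
$$\lim_{\ell\to\infty}\limsup_{D\to\infty}r^q(\mathfrak c;a,\ell)=\lim_{\ell\to\infty}\liminf_{D\to\infty}r^q(\mathfrak c;a,\ell).$$
*The common value is independent of $a>0$ and of the choice of $\beta$ in its class $\alpha$. We denote it by $h^q_{\mathcal U}(\alpha)$. It is locally Lipschitz in $\alpha$, uniformly in $\mathcal U$, and Theorem B holds.*

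*Moreover, for small $\delta>0$ and all sufficiently large $\ell_0$, every chart of depth at least $\ell_0/\delta^2$ satisfies*
$$\sum_qr^q(\mathfrak c;a,\ell_0)\ge\sum_qh^q_{\mathcal U}(\alpha)-C\delta.\tag{4.8}$$

*Proof.* Write $\bar h^q(\beta,a)$ for the upper limit. Let $\mathfrak c=(\psi,D,\varphi)$ have depth $D\ge\ell_0/\delta^2$. Apply Section 4.3 to $(\psi,D/3,\varphi)$, and let $\mathsf x_q,\mathsf y_q$ be the limits of $[x_q],[y_q]$ along $\mathcal U$. Proposition 4.3(1) gives
$$r^q(\mathfrak c;a,\ell_0)\ge M_q(\beta)-\mathsf y_q-\mathsf x_{q-1}-C\delta.\tag{4.9}$$

**Step 1.** Let $\beta'$ satisfy $\|\{\beta'\}-\{\beta\}\|\le\delta$, and let $a'>0$. We claim that, if $\ell_0$ is large in terms of $\beta,\beta',a'$, then
$$\bar h^q(\beta',a')+\max(\mathsf x_q+\mathsf x_{q-1},\ \mathsf y_q+\mathsf y_{q-1})\le M_q(\beta)+C\delta.\tag{4.10}$$
It is enough to prove this with $\bar h^q(\beta',a')$ replaced by $R=\min(\bar h^q(\beta',a'),M_q(\beta)+1)$.

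Put $\ell=\ell_0/\delta$ and $D'=\ell/(C_1\delta)$, where $C_1$ is a large constant. Choose a chart $(\psi_*,D_*,\varphi_*)$ for $\beta'$, of very large depth, carrying $(a',\ell)$-systems with $[r]\le R$ and $\lim_{\mathcal U}[r]\ge R-\delta$.

Write $\beta-\beta'=\sum c_i\gamma_i+dd^cg$, with $\sum|c_i|\le\delta$. Take functions $\psi_i$ of very large depth from Theorem 3.1. Apply Lemma 2.1 to $\psi,\psi_*,\psi_1,\dots,\psi_m$ to obtain $\psi'$.

If $C_1$ is large, then $U'=\{\psi'>-3D'\}$ lies in $\{\psi>-D/3\}\cap\{\psi_*>-D_*\}$. Its closure lies in all the Stein sets involved. On their intersection,
$$\varphi'=\varphi_*-\sum c_i\psi_i+g$$
is a potential of $\beta$, and $|\varphi'-\varphi_*|\le C\delta|\psi'|+C+\sup|g|$. So (4.1) holds with a constant $a''\ge\max(a',1)$ independent of the charts. We take $\ell_0\ge a''$.

Apply Proposition 4.2, and change gauge from $\varphi'$ to $\varphi$. We obtain $(\ell/200,\ell/5)$-systems in $(\{\psi>-D/3\},\varphi)$ with
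$$[r']\ge[r]-C\delta-o(1),\qquad[\Delta']\le C\delta\ell+o(1).$$
Proposition 4.3(2) now gives (4.10).

**Step 2.** Take $(\beta',a')=(\beta,a)$. Sum (4.10) over $q$, once for $\mathsf x$ and once for $\mathsf y$, and average. This gives
$$\sum_q\bar h^q(\beta,a)\le\sum_q\big(M_q(\beta)-\mathsf x_q-\mathsf y_q\big)+C\delta.$$
By (4.9), the right side is at most $\sum_qr^q(\mathfrak c;a,\ell_0)+C\delta$. This proves (4.8).

If $\ell_0$ is large and $\mathfrak c$ is sufficiently deep, we also have $r^q(\mathfrak c;a,\ell_0)\le\bar h^q(\beta,a)+\delta$ for every $q$, by definition. Each inequality that we summed is then an equality up to $O(\delta)$. In particular,
$$r^q(\mathfrak c;a,\ell_0)=\bar h^q(\beta,a)+O(\delta),\qquad M_q(\beta)=\bar h^q(\beta,a)+\mathsf x_q+\mathsf x_{q-1}+O(\delta).\tag{4.11}$$
The first relation shows that the two limits agree. The second gives Theorem B: let $\delta\to0$ and take for $(\rho_q)$ a limit point of $(\mathsf x_q)$.

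**Step 3.** Comparing (4.10) with (4.11), we find
$$\bar h^q(\beta',a')\le\bar h^q(\beta,a)+C\delta.$$
For cohomologous forms we may let $\delta\to0$, which proves independence of $\beta$ and $a$. Taking harmonic representatives gives the local Lipschitz estimate. ∎

## 5. Basic properties

We now prove Theorem A, except for the equality in (5). By Theorem 4.4, changing the norms of a system by bounded factors has no effect on the limit.

**Homogeneity and continuity.** Replacing $\varphi$ by $\lambda\varphi$ amounts to replacing $k$ by $\lambda k$. Hence $h^q_{\mathcal U}(\lambda\alpha)=\lambda^nh^q_{\lambda\mathcal U}(\alpha)$. Taking the supremum over $\mathcal U$ and using Theorem 4.4 gives (1).

**Serre duality.** Use charts on which $K_X$ is trivial, and exchange $S$ and $T$.

**Bimeromorphic invariance.** Choose a Kähler form $\omega'\ge\pi^*\omega$ on $X'$. By Corollary 3.3, there are arbitrarily deep charts over which $\pi$ is an isomorphism. They pull back to charts on $X'$, with equivalent norms. This proves (3). Taking $\pi$ to be the identity shows that the construction is independent of $\omega$.

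**The volume.** We have $\operatorname{vol}\alpha=\inf_{\beta\in\alpha}M_0(\beta)$ for every class $\alpha$ [LMMQ26, Corollary 0.5]. This formula is unconditional, and also follows from [Tos26]. So Theorem B gives $h^0_{\mathcal U}(\alpha)\le\operatorname{vol}\alpha$.

For the converse, suppose $\alpha$ is big and fix $\varepsilon>0$. By [Bou02], there are a Kähler current $\Theta=\beta+dd^cu$ with $u\le0$, and an open set $\Omega$ near whose closure $u$ is smooth, such that $\int_\Omega\Theta^n\ge\operatorname{vol}\alpha-\varepsilon$.

Fix $\ell\ge1$, take a very deep chart, and put $\delta=4\ell/D$. The weight $\Phi=\varphi+u+\delta\psi$ has curvature at least $\Theta-\delta\omega\ge c\,\omega$. Apply Theorem 2.4 on $\Omega\cap\{\delta\psi>-1\}$. By (2.1), we get a quasi-harmonic space $V$ of compactly supported functions for $\Phi$, with $[\dim V]\ge\operatorname{vol}\alpha-2\varepsilon-o(1)$.

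Hörmander's estimate on the Stein set gives holomorphic functions $s(e)$, linear in $e\in V$, with $\|s(e)-e\|_\Phi=o(1)\|e\|_\Phi$. Let $\zeta$ be a cutoff supported in the core and equal to $1$ on $\{\psi\ge-D/2\}$. Pair $\zeta s(e)$ with the top-degree forms $\bar f\exp(-k\Phi)\,dV_\omega$, for $f\in V$. After normalization, this is an $(a,\ell)$-system with $a=2+\sup_\Omega|u|$. Since $a$ is independent of $\ell$ and $D$, part (2) follows.

**Semicontinuity.** Choose smooth families of Kähler forms $\omega_t$ and of $(1,1)$-forms $\beta_t\in\alpha_t$. Fix $\delta$, a large $\ell_0$, and a very deep chart on $X_0$ for which (4.11) holds.

Its Stein set has a Stein neighbourhood in the total space [Siu76]. Lifting $\partial/\partial t$ trivializes the family holomorphically over a Stein neighbourhood of $\{\psi\ge-3D\}$. There $\beta_t$ is exact, because $\alpha_t$ is flat. By the open mapping theorem, it has potentials $\varphi_t\to\varphi$.

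Choose a smooth convex nondecreasing function $\chi$, equal to the identity on $[-D,0]$ and constant on $(-\infty,-2D]$. For small $t$, the function $\chi(\psi)/2$ extends by a constant to an $\omega_t$-psh function on $X_t$.

Repeat Step 1 of Theorem 4.4, performing the excision on $X_t$ with this function in place of $\psi$. The constants are uniform in $t$. Change gauge to $\varphi_t$, and transport the resulting systems to $X_0$. We obtain (4.10) with $h^q_{\mathcal U}(\alpha_t)$ on the left. Thus $h^q_{\mathcal U}(\alpha_t)\le h^q_{\mathcal U}(\alpha_0)+C\delta$ for small $t$.

To pass to the supremum over $\mathcal U$, we need uniformity. Fix $\ell_0$ and take a chart of depth $D$. The argument gives (4.10) for all $\mathcal U$, on a neighbourhood of $t=0$ depending only on these data. If $\mathcal U_j\to\mathcal U$ in the compact space of ultrafilters, then $\lim_{\mathcal U_j}[x_q]\to\lim_{\mathcal U}[x_q]$. Choosing the data to satisfy (4.11) for $\mathcal U$, we see that $h^q_{\mathcal U}(\alpha_t)$ is jointly upper semicontinuous at $(\mathcal U,0)$. Compactness now gives (4).

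**Line bundles.** Let $\beta$ be the curvature of a metric on $L$. An orthonormal basis of harmonic forms with values in $L^{\lfloor k\rfloor}$, together with its Hodge dual, is a system on all of $X$ with no error. The proof of Proposition 4.2 applies to it with $\Omega=X$ and $w_0=0$.

Take a chart on which $L$ has a holomorphic frame $\sigma$, with $\varphi=-\log|\sigma|^2$. The proof of (4.10), followed by (4.11), gives
$$\lim_{\mathcal U}\big[\dim H^q(X,L^{\lfloor k\rfloor})\big]\le h^q_{\mathcal U}(c_1(L)).\tag{5.1}$$

## 6. The projective case

The following result completes the proof of Theorem A.

**Theorem 6.1.** *If $X$ is projective, then (5.1) is an equality.*

The idea is that an excess of approximate classes would make a nonzero integer polynomial too small.

*Proof.* Replacing $k$ by $\lfloor k\rfloor$ changes the norms on a chart by bounded factors, so we take $k$ to be a large integer.

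**Step 1.** We pass to a finite complex. Choose a very ample line bundle $B$ such that $L\otimes B$ is very ample. Give both positively curved metrics, and give $L$ the induced metric. Choose sections $\sigma_0,\dots,\sigma_n$ of $B$ without common zeros. The Koszul complex of the $\sigma_i^k$ resolves $L^k$ by the bundles
$$E^j=\Lambda^{j+1}\mathbb C^{n+1}\otimes(L\otimes B^{j+1})^k,\qquad0\le j\le n.$$
Put $P^j=H^0(X,E^j)$, with differential $d^j$.

The complex $P^\bullet$ is homotopy equivalent to the Dolbeault complex of $L^k$, through maps and homotopies of $L^2$-norm at most $e^{Ck}$. To see this, consider the Dolbeault double complex of $E^\bullet$. In the Dolbeault direction there is a bounded contraction, by the Bochner–Kodaira inequality. In the Koszul direction there is the standard pointwise contraction $h$, with $h^2=0$, and both $h$ and $[\bar\partial,h]$ are bounded by $e^{Ck}$. The usual finite zigzag formulas then give the required bounds.

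Suppose that $L^k$ has a $(3,\ell-2)$-system $(S,T)$ of rank $r$, where $\ell$ is large. We obtain maps $i\colon\mathbb C^r\to P^q$ and $p\colon P^q\to\mathbb C^r$ with
$$\|i\|,\|p\|\le e^{Ck},\qquad\|pi-1\|,\ \|d^qi\|,\ \|pd^{q-1}\|\le e^{(C-\ell/2)k}.$$
Let $\Pi$ be the spectral projector of $dd^*+d^*d$ for the interval $[0,e^{-2k\ell/5}]$. Then $p\Pi i=1+o(1)$, so $\Pi$ has rank at least $r$. In other words:

$(*)$ The maps $d^{q-1}$ and $d^q$ together have at most $\dim P^q-r$ singular values greater than $e^{-k\ell/5}$.

**Step 2.** We spread out. Fix a point of $X$, rational local coordinates and frames at that point, and bases of the spaces $H^0(L\otimes B^{j+1})$. Let $\sigma$ be the product of $\sigma_0$ with a nonzero section of $L\otimes B$. Then $X\setminus\{\sigma=0\}$ is affine, and $L$ is trivial on it.

All these data are defined over a finite extension $\mathbb K$ of $\mathbb Q(y_0)$, where $y_0\in\mathbb C^d$ has algebraically independent coordinates. They extend to an algebraic family $X_y$, which we parametrize by $y$ near $y_0$. Step 1 holds uniformly in $y$, and $\dim P^q$ is constant.

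Suppose that (5.1) is strict. Use the charts whose function $\psi$ is the normalization of $c\log(|\sigma|^2+e^{-4D/c})$, for a fixed small $c>0$. Their cores exhaust $X\setminus\{\sigma=0\}$. So, for large $\ell$, Theorem 4.4 bounds each $r^j(\mathfrak c;1,\ell)$ above by $h^j_{\mathcal U}(c_1(L))+\delta$, at every depth. Together with (4.8), this gives a lower bound in each degree at depth $\ell/\delta^2$.

Fix $\delta$ small. There is then $\varepsilon>0$ with the following property. For every large $\ell$, and for arbitrarily large $k$, there is a $(1,\ell)$-system supported in $\{|\sigma|>e^{-C\ell}\}$ with
$$r\ge\dim H^q(X,L^k)+\varepsilon k^n.\tag{6.1}$$

The complement of $\{\sigma=0\}$ in the family is affine and smooth over the base. So the fields $\partial/\partial y_i$ lift to algebraic vector fields with poles of bounded order along $\{\sigma=0\}$. If $|y-y_0|\le e^{-C'\ell}$, their flows embed $\{|\sigma|>e^{-C\ell}\}$ holomorphically in $X_y$. The distortion is bounded, and the potential changes by at most $1$. We therefore get a $(3,\ell-2)$-system of the same rank on each such $X_y$.

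**Step 3.** We construct an integer polynomial. The space $P^j$ is spanned by monomials of degree $k$ in the chosen sections. An element of $P^{j+1}$ is determined by its Taylor coefficients of order at most $Ck$ at the chosen point. Composing $d^j$ with these two maps gives a matrix $A_j(y)$, whose rank at $y_0$ is that of $d^j$. The two auxiliary maps have norm at most $e^{Ck}$, uniformly in $y$.

Choose nonzero minors of $A_{q-1}(y_0)$ and $A_q(y_0)$ of the largest possible orders, and let $F(y)$ be their product. Their orders add up to $\dim P^q-\dim H^q(X,L^k)$. By $(*)$ and (6.1),
$$|F(y)|\le\exp\big((C-\varepsilon\ell/5)k^{n+1}\big)\qquad\text{for }|y-y_0|\le e^{-C'\ell}.\tag{6.2}$$

Write $\mathbb K$ as the fraction field of $R=\mathbb Z[y][\theta]$, where $\theta$ is integral over $\mathbb Z[y]$. The *size* of an element of $R$ is the maximum of the degrees and logarithmic heights of its coordinates in $\mathbb Z[y]$.

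We use Eisenstein's theorem in the following form. For finitely many algebraic power series over $\mathbb K$, there is a nonzero $g\in\mathbb Z[y]$ such that each coefficient of order $\nu$, multiplied by $g^{\nu+1}$, lies in $R$ and has size $O(\nu+1)$. For rational functions in étale coordinates, this follows by applying the method of majorants to their implicit equations.

Thus $g^{Ck}A_j$ has entries in $R$ of size $O(k)$. Clear denominators in $F$ and take the norm to $\mathbb Z[y]$. We get a nonzero integer polynomial of size at most $H=Ck^{n+1}$. The other conjugates are bounded by $e^{Ck^{n+1}}$ near $y_0$, so this polynomial also satisfies (6.2).

Put $\rho=e^{-C'\ell}$. For large $\ell$, the polynomial is bounded by $\rho^{c'H}$ on $\{|y-y_0|\le\rho\}$, where $c'>0$ is independent of $\ell$. This contradicts Lemma A.1. ∎

## Appendix A. Integer polynomials near a transcendental point

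The proof below follows Gelfond's method of resultants. We use the maximum norm on $\mathbb C^d$.

**Lemma A.1.** *Let $y_0\in\mathbb C^d$ have algebraically independent coordinates, and let $c>0$. For all sufficiently small $\rho>0$, every $H\ge1$ and every nonzero $P\in\mathbb Z[y]$ of size at most $H$ satisfy*
$$\sup_{|y-y_0|\le\rho}|P(y)|>\rho^{cH}.$$

*Proof.* We argue by induction on $d$, the case $d=0$ being clear. We may assume $c\le1$. Suppose the inequality fails for a very small $\rho$.

Write $P=P_1F$, where $P_1$ collects the irreducible factors which involve $y_d$ and have multiplicity greater than $cH/4$. By multiplicativity of the Mahler measure, $F$ has size $O(H)$, and these irreducible factors have bounded size. They belong to a finite set, and none of them vanishes at $y_0$. Hence $|P_1|\ge e^{-CH}$ near $y_0$, and $|F|\le\rho^{3cH/4}$ on the polydisc.

As a polynomial in $y_d$, the polynomial $F$ has at most $H$ roots, each of multiplicity at most $cH/4$. We can therefore choose integers $0\le\lambda_i\le H+1$ such that
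$$F_1=\sum_{i\le cH/4}\lambda_i\,\frac{\partial_d^iF}{i!}$$
has no root in common with $F$. Its size is $O(H)$.

Expand $F$ and $F_1$ in powers of $y_d-y_{0,d}$. By Cauchy's estimates, their coefficients of order at most $cH/8$ are bounded by $\rho^{cH/6}$ on the polydisc in the other variables.

If $\deg_{y_d}F\le cH/8$, the leading coefficient of $F$ contradicts the induction hypothesis. Otherwise, at least $cH/8$ rows of the Sylvester matrix of $F$ and $F_1$ have all their entries bounded by $\rho^{cH/6}$. The resultant is then a nonzero integer polynomial in $d-1$ variables, of size $O(H^2)$, bounded by $e^{CH^2}\rho^{c^2H^2/48}$. This again contradicts the induction hypothesis. ∎
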